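\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{{\bf M}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Example}{Example}

\allowdisplaybreaks
\begin{document}
\title[Unitary equivalence to a complex symmetric matrix]
{Unitary equivalence to a complex symmetric matrix: optimal trace criteria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the traces of the words of length at most $3n-3$ in $T$ and $T^*$
determine $T\in\M_n(\C)$ up to unitary equivalence. For every $n\geq 3$ this length is
optimal, even for deciding whether $T$ is unitarily equivalent to its transpose.
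The best previous general bound was of order $n\log n$. We deduce a criterion, valid in all
dimensions, for unitary equivalence to a complex symmetric matrix, and we remove one of
the seven conditions in the $4\times4$ test of Garcia, Poore, and Tener. The method also
shows that every set of complex $n\times n$ matrices has length less than $3n/\sqrt2-2$.
\end{abstract}

\maketitle

\section{Introduction}

Write $A\cong B$ when $A,B\in\M_n(\C)$ are \emph{unitarily equivalent}, that is, conjugate
by a unitary matrix. In the terminology of \cite{Tener}, a matrix $T$ is \emph{UECSM} if
$T\cong S$ for some $S=S^t$. Such a matrix satisfies $T\cong T^t$. Garcia and Tener
\cite{UET} showed that the converse holds for $n\leq7$ and fails for $n\geq8$.

Garcia, Poore, and Tener \cite[Thm.~1]{GPT} characterized the $4\times4$ matrices which are
UECSM by the vanishing of seven traces, of degrees between six and ten. Their argument
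starts from a computer-generated list of matrix invariants, and such lists are
available only in very small dimensions. Our purpose is to treat all dimensions at
once and to find out exactly how long the words in such a test must be.

The answer is $3n-3$. We state the result and show that it is sharp in Section
\ref{SectionTrace}. The upper bound comes from a theorem about algebras in which the span
of the words grows slowly at some stage (Sections \ref{SectionGrowth} and
\ref{SectionBound}). The same theorem gives a linear bound in Paz's problem on the
length of a matrix algebra (Section \ref{SectionLength}). Finally, we supply the one
further condition that is needed to recognize UECSM matrices in dimensions eight and
above (Section \ref{Section78}).

\section{Trace criteria}\label{SectionTrace}

Specht \cite{Specht} proved that $A\cong B$ if and only if $\tr w(A,A^*)=\tr w(B,B^*)$ for
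every word $w$ in two letters. Let $\tau(n)$ be the least integer such that words of length at most
$\tau(n)$ suffice on $\M_n(\C)$. Pearcy \cite{Pearcy} obtained $\tau(n)\leq2n^2$. The work of
Pappacena \cite{Pappacena} and Shitov \cite{Shitov} lowered the bound to $O(n^{3/2})$ and then
to $O(n\log n)$. The best asymptotic estimate that we know of is Sprung's \cite{Sprung}:
\begin{equation*}
\tau(n)\leq 4n\log_2n-4n\log_2\log_2n+10n+1 .
\end{equation*}
In low dimensions, the generators found by Djokovi\'c \cite{Djokovic} give $\tau(4)\leq10$ and
$\tau(5)\leq15$. The following theorem shows that $\tau(n)=3n-3$ for all $n\geq3$.

\begin{Theorem}\label{TheoremMain}
Let $n\geq2$ and let $A_1,\ldots,A_g,B_1,\ldots,B_g\in\M_n(\C)$. If
\begin{equation*}
\tr w(A_1,\ldots,A_g)=\tr w(B_1,\ldots,B_g)
\end{equation*}
for all words $w$ of length at most $3n-3$, then the same holds for all words.
In particular, $A\cong B$ if and only if $\tr w(A,A^*)=\tr w(B,B^*)$ for all words of length at
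most $3n-3$. For $n\geq3$, length $3n-4$ does not suffice, even when $B=A^t$.
\end{Theorem}

Sharpness is established in Example \ref{ExampleSharp} below, and the rest is proved in
Section \ref{SectionBound}. Let $\widetilde w$ denote the word $w$ read backwards. Since
$\tr w(T^t,\overline T)=\tr\widetilde w(T,T^*)$, Theorem \ref{TheoremMain} and \cite{UET} yield
the following test, which is completed for $n\geq8$ by Theorem \ref{TheoremAll}.

\begin{Corollary}\label{CorollaryUET}
Let $n\geq2$ and $T\in\M_n(\C)$. Then $T\cong T^t$ if and only if
\begin{equation}\label{eq-Reverse}
\tr w(T,T^*)=\tr\widetilde w(T,T^*)\quad\text{for all words $w$ of length at most $3n-3$}.
\end{equation}
For $n\leq7$, this is equivalent to $T$ being UECSM.
\end{Corollary}

For $n=4$, degree nine is therefore enough. This much was found, for pairs of Hermitian
matrices and with a different list of traces, by del Aguila and Aguilar-Saavedra \cite{dAAS}.
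For the list in \cite{GPT}, it means that the last condition is redundant.

\begin{Corollary}
Let $T\in\M_4(\C)$ and put $S=T^*$. Then $T$ is UECSM if and only if the six matrices
\begin{gather*}
T[T,S^2]TS,\qquad T[T^2,S^2]TS,\qquad T^2[T,S^2]T^2S,\\
T[T^2,S^3]TS,\qquad T\big((T^2S)^2-(ST^2)^2\big)TS,\qquad T^2S[S,T]ST^2S
\end{gather*}
have trace zero.
\end{Corollary}

\begin{proof}
By \cite[Thm.~4.2 and the proof of Thm.~4.4]{Djokovic}, the graded algebra generated by the
functions $\tr w(T,T^*)$ is generated by twenty of them and their complex conjugates. One of
the twenty has degree ten, so the other nineteen determine all traces of degree at most nine.
It is shown in \cite[Sect.~2]{GPT} that these nineteen agree on $T$ and $T^t$ exactly when the
six traces above vanish. Now apply Corollary \ref{CorollaryUET}.
\end{proof}

\begin{Example}\label{ExampleSharp}
Let $n\geq3$. Choose distinct real numbers $a_1,\ldots,a_n$ and put
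$c_j=\prod_{k\neq j}(a_j-a_k)^{-1}$. By Lagrange interpolation, $h_m=\sum_jc_ja_j^m$ equals
$0$ for $0\leq m\leq n-2$ and $1$ for $m=n-1$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices.
The matrix $H_j=c_j(\sigma_1+a_j\sigma_2+a_j^2\sigma_3)$ is selfadjoint with trace zero, so
$H_j+\|H_j\|I=v_jv_j^*$ for some $v_j\in\C^2$. Set
\begin{equation*}
V=(v_1|\cdots|v_n),\qquad P=\diag(a_1,\ldots,a_n),\qquad Q=V^*V,\qquad T=P+iQ .
\end{equation*}
Then $G_m=VP^mV^*=\mu_mI+h_m\sigma_1+h_{m+1}\sigma_2+h_{m+2}\sigma_3$ with $\mu_m$ real, and
\begin{equation}\label{eq-Pauli}
\tr(QP^{m_1}\cdots QP^{m_k})=\tr(G_{m_1}\cdots G_{m_k}).
\end{equation}
A product of Pauli matrices has real trace unless all three occur in it. Thus
\eqref{eq-Pauli} is real unless the exponents in three different positions are at least $n-1$, $n-2$, and
$n-3$, respectively. It follows that every word in $P,Q$ of length less than $3n-3$ has
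real trace. On the other hand, $\tr(QP^{n-1}QP^{n-2}QP^{n-3})$ has imaginary part $2$, because
$\tr\sigma_1\sigma_2\sigma_3=2i$.

Passing from $T$ to $T^t$ conjugates the trace of each word in $P,Q$. Moreover, the words
of a given length in $T,T^*$ are linear combinations of the words of that length in $P,Q$, and conversely.
Hence $T$ and $T^t$ have the same traces up to length $3n-4$, although $T\not\cong T^t$.
In particular, $T$ is not UECSM.
\end{Example}

\section{Algebras of slow growth}\label{SectionGrowth}

Let $F=\C\langle x_1,\ldots,x_g\rangle$ be the free algebra, put $x_0=1$, and let $F_j$ be the
span of the words of length at most $j$. If $R$ is a quotient of $F$, then $R_j$ denotes the
image of $F_j$, with $R_{-1}=0$. For a finite-dimensional subspace $U\subseteq R$, we set
\begin{equation*}
\partial U=\dim UR_1-\dim U,\qquad d_j(R)=\dim R_j-\dim R_{j-1}.
\end{equation*}

For the rest of this section, $R$ is a finite-dimensional semisimple quotient of $F$. We
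write $\bar p$ for the image of $p\in F$ in $R$, and we call the simple summands of $R$ its
\emph{blocks}. Fix $s>\dim R$. Let $X_0,\ldots,X_g$ be $s\times s$ matrices of independent
indeterminates, and let $K$ be the field generated over $\C$ by their entries. By a theorem of
Amitsur, the algebra generated by the $X_h$ becomes a division algebra $D\subseteq\M_s(K)$ once
its nonzero central elements are inverted. The center $Z$ of $D$ lies in $K$, and
$D\otimes_ZK=\M_s(K)$. For this and the other facts about polynomial identities used below,
see \cite{Rowen}. With $z$ a central variable, put
\begin{equation*}
O=D[z],\qquad \Delta=D\otimes_ZZ(z),\qquad y=\sum_{h=0}^gX_h\otimes x_h\in D\otimes F .
\end{equation*}
Then $\Delta$ is a division algebra of finite dimension over $Z(z)$. We keep the name $y$ for
the image of $y$ when $F$ is replaced by a quotient. Modules over $D$, $O$, and $\Delta$
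are left modules, and unadorned tensor products are over $\C$.

The next theorem says that a single small value $d_k(R)$, not too near either end of the
filtration, forces blocks of $R$ to be quotients of an algebra of at most linear growth.

\begin{Theorem}\label{TheoremGrowth}
Let $f$ be a nonzero linear functional on $R$ which vanishes on $R_{N-1}$. Suppose that for
some $k$,
\begin{equation}\label{eq-Slow}
d:=d_k(R)\leq\min\{k,\ N-k,\ (N+2)/3\}.
\end{equation}
Then $F$ acts by $\Delta$-linear maps on a $\Delta$-vector space $M$ of dimension $\rho$,
where $1\leq\rho\leq d$, in such a way that the image $\Lambda$ of $F$ in $\End_\Delta(M)$ has
the following properties.
\begin{enumerate}
\item There is $e\in M$ such that $F_{\rho-1}e$ spans $M$ and $ze=\sum_{h=0}^gX_hx_he$.
\item If $p\in F_{N+2-2d}$ and $\bar p=0$, then $p$ vanishes in $\Lambda$.
\item The sequence $d_j(\Lambda)$ is bounded.
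\item Let $S$ be a block of $R$, of size $m\times m$, on which $f$ is nonzero. If
\begin{equation}\label{eq-Room}
\dim R<m(N+2-d-\rho)+\rho(N+3-2\rho),
\end{equation}
then the surjection $F\to S$ factors through $\Lambda$, and $m\leq\rho$.
\end{enumerate}
\end{Theorem}

We need four lemmas. The irreducibility in the first is due to Helton, Klep, and
Vol\v ci\v c \cite{HKV} for large $s$; we include a short proof. The use of a division algebra
to control the ranks of matrix pencils goes back at least to \cite{IQS}.

\begin{Lemma}\label{LemmaIrreducible}
Let $S=\M_m(\C)$ be a block of $R$. The reduced characteristic polynomial $\chi\in Z[z]$ of
the image of $y$ in $\M_m(D)$ is irreducible. Every $O$-module $Q$ with $\dim_DQ<m$ is
annihilated by a polynomial in $Z[z]$ which is prime to $\chi$.
\end{Lemma}

\begin{proof}
Let $A_h\in S$ be the image of $x_h$. We first show that
$P(X)=\det\sum_hX_h\otimes A_h$ is an irreducible polynomial in its $L=(g+1)s^2$ variables.
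Its zero set is the union of the projections of the varieties
\begin{equation*}
\Gamma_i=\Big\{([\xi],X):\ \xi\in\C^{m\times s},\ \operatorname{rank}\xi=i,\
\sum_hA_h\xi X_h^t=0\Big\},\qquad 1\leq i\leq m,
\end{equation*}
where $[\xi]$ is the line spanned by $\xi$. If $\xi$ has column space $E$, then the
linear map $X\mapsto\sum_hA_h\xi X_h^t$ has rank $s\dim\sum_hA_hE$. For $i<m$ this is at least
$s(i+1)$, since $E$ is not invariant, and so
\begin{equation*}
\dim\Gamma_i\leq i(m+s-i)-1+L-s(i+1)<L-1 .
\end{equation*}
For $i=m$ the map is onto, so $\Gamma_m$ is irreducible of dimension $L-1$. Therefore
the hypersurface $P=0$ is irreducible, and at a general point of it the kernel is spanned by a single
$\xi$ of rank $m$. The differential of $P$ at that point is a nonzero functional composed with the
surjection $X\mapsto\sum_hA_h\xi X_h^t$. Hence $P$ is not a proper power, and so it is irreducible.

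Since $\chi=\pm P(X_0-zI,X_1,\ldots,X_g)$, Gauss's lemma shows that $\chi$ is irreducible over $K$.
It has degree $ms$. The action of $z$ on $Q$ is annihilated by its own reduced characteristic
polynomial, which has degree $s\dim_DQ<ms$.
\end{proof}

The second lemma extends Bergman's gap theorem, whose connection with the length problem
is exploited in \cite{Pappacena}. We use the following form of it
\cite[Ch.~2]{KL}, \cite{BB}. If a set of words is closed under taking subwords and contains at most $r$ words of
length $r$, for some $r\geq1$, then the number of its words of length $j$ is bounded in $j$.

\begin{Lemma}\label{LemmaBergman}
Let $\Lambda$ be a quotient of $F$ and let $r\geq1$. If some finite-dimensional subspace
$W\supseteq\Lambda_{r-1}$ has $\partial W\leq r$, then the sequence $d_j(\Lambda)$ is bounded.
\end{Lemma}

\begin{proof}
Order words by length and then lexicographically. Call a word \emph{normal} if its image in
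$\Lambda$ is not a combination of smaller words. The normal words form a basis of $\Lambda$,
they are closed under taking subwords, and $d_j(\Lambda)$ of them have length $j$. The set
$\lead W$ of leading normal words of nonzero elements of $W$ has cardinality $\dim W$.

If $w\in\lead W$ and $wx_h$ is normal, then $wx_h\in\lead(W\Lambda_1)$. So at most $r$ such words
$wx_h$ lie outside $\lead W$, and each of these has length at least $r$. Choose $c\geq r$ greater than
all lengths in $\lead W$. A normal word of length at least $c$ begins with one of these words,
namely its shortest prefix outside $\lead W$. Consequently the set
\begin{equation*}
\{u:\ uu'\text{ is normal for some word $u'$ of length $c$}\}
\end{equation*}
has at most $r$ words of length $r$. It is closed under taking subwords, so it has at most $C$
words of each length, for some $C$. Thus $d_{j+c}(\Lambda)\leq Cg^c$.
\end{proof}

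\begin{Lemma}\label{LemmaTsen}
Let $\dim_\Delta M=\rho$, and let $\Lambda\subseteq\End_\Delta(M)$ be a quotient of $F$ for
which $d_j(\Lambda)$ is bounded. If $\M_m(\C)$ is a quotient of $\Lambda$, then $m\leq\rho$.
If $m=\rho$, then $\Lambda$ is prime, and inverting its nonzero central elements gives
$\M_m(\Bbbk)$ for some field $\Bbbk\supseteq\C$.
\end{Lemma}

\begin{proof}
Take a composition series of the $(\Delta\otimes\Lambda)$-module $M$. The annihilators in
$\Lambda$ of the factors are prime ideals with product zero. Hence the annihilator $\mathfrak q$
of some factor $M'$ lies in the kernel of $\Lambda\to\M_m(\C)$.

The prime algebra $\Lambda/\mathfrak q$ satisfies a polynomial identity, since $\Delta$ is
finite over its center. By Posner's theorem, inverting its nonzero central elements gives a
finite-dimensional central simple algebra over a field $\Bbbk$. As $\dim\Lambda_j=O(j)$, the
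transcendence degree of $\Bbbk$ over $\C$ is at most one. By Tsen's theorem \cite[Ch.~6]{GS}, every
central simple algebra over such a field is split, so ours is $\M_q(\Bbbk)$ for some $q$.

By Schur's lemma, the nonzero central elements of $\Lambda/\mathfrak q$ are invertible on $M'$.
Thus $\M_q(\Bbbk)$ acts $\Delta$-linearly on $M'$, and its diagonal matrix units give
$q\leq\dim_\Delta M'\leq\rho$. Since $\M_m(\C)$ inherits the standard identity of degree $2q$,
we have $m\leq q$. If $m=\rho$, then $q=m$, $M'=M$, and $\mathfrak q=0$.
\end{proof}

The last lemma uses Hamidoune's isoperimetric method, in a linear form like that of \cite{BSZ}.
It depends on the elementary relations
\begin{equation}\label{eq-Submodular}
\partial(V+V')+\partial(V\cap V')\leq\partial V+\partial V',\qquad
\partial(\gamma V)=\partial V,
\end{equation}
where $\gamma$ is a unit of $R$, and on the fact that $R_1$ is spanned by units.

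\begin{Lemma}\label{LemmaCut}
Suppose that $R_{N-1}\neq R$ and $d=d_k(R)\leq\min\{k,N-k\}$. Then there are integers
$0\leq a\leq b$ and a subspace $U$ such that, with $r=\partial U$,
\begin{equation}\label{eq-Admissible}
R_a\subseteq U\subseteq R_b,\qquad r\leq a+1,\qquad r+b-a\leq d,\qquad r+2b-a\leq N-1 .
\end{equation}
They may be chosen so that $r\geq1$ and some subspace $W$ satisfies
\begin{equation*}
R_{r-1}\subseteq W,\qquad\partial W\leq r,\qquad R_{a+1-r}W\subseteq U .
\end{equation*}
\end{Lemma}

\begin{proof}
We have $k\geq1$, because $d_0(R)=1$. The triple $(U,a,b)=(R_{k-1},k-1,k-1)$ satisfies
\eqref{eq-Admissible}. Among all triples which do, choose one with $r$ minimal. Since
$1\in U\subseteq R_{N-1}\neq R$, the subspace $U$ is not a right ideal, so $r\geq1$.
If $r=a+1$, take $W=U$. Assume now that $a\geq r$, and put $U^+=R_1U$.

If $R_{a-1}\subseteq V\subseteq U$, then $\partial V\geq r$, for otherwise $(V,a-1,b)$ would
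contradict minimality. The triple $(U^+,a+1,b+1)$ shows in the same way that $\partial U^+\geq r$.
Next let $U\subseteq V\subseteq U^+$, and let $\gamma\in R_1$ be a unit. Since
$R_{a-1}\subseteq\gamma^{-1}V\cap U\subseteq U$, we have $\partial(V\cap\gamma U)\geq r$.
By \eqref{eq-Submodular}, $\partial(V+\gamma U)\leq\partial V$. Repeating this with units which
span $R_1$ gives $\partial V\geq\partial U^+\geq r$. Finally, if $R_a\subseteq V\subseteq U^+$, then
\begin{equation*}
\partial V\geq\partial(V\cap U)+\partial(V+U)-r\geq r .
\end{equation*}

For $0\leq j\leq a$, consider the subspaces between $R_j$ and $U^+$ which minimize $\partial$.
By \eqref{eq-Submodular} there is a smallest one, say $P_j$. We have just seen that $P_a\subseteq U$.
Let $j<a$, and let $\gamma\in R_1$ be a unit with $\gamma P_j\subseteq U^+$. Then
\begin{equation*}
\partial(P_j\cap\gamma^{-1}P_{j+1})+\partial(\gamma P_j+P_{j+1})\leq\partial P_j+\partial P_{j+1}.
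\end{equation*}
The two subspaces on the left lie in $U^+$ and contain $R_j$ and $R_{j+1}$, respectively. Both are
therefore minimizers, and so $\gamma P_j\subseteq P_{j+1}$. The case $\gamma=1$ shows that every
$P_j$ lies in $U$. Hence every unit $\gamma\in R_1$ qualifies, and $R_1P_j\subseteq P_{j+1}$.
Take $W=P_{r-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremGrowth}]
Take $U,W,a,b,r$ from Lemma \ref{LemmaCut}. We regard $\Delta$ as a subring of $D((z^{-1}))$
and call an element \emph{proper} if it involves only negative powers of $z$. Each element of
$\Delta$ is uniquely the sum of an element of $O$ and a proper element. Extend $f$ to a
$\Delta$-linear map $\Delta\otimes R\to\Delta$, and define
\begin{equation*}
\Theta(u)=f\big(u(z-y)^{-1}\big),\qquad u\in\Delta\otimes R .
\end{equation*}
We also apply $\Theta$ to elements of $\Delta\otimes F$, through their images. For $u\in D\otimes R$,
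\begin{equation}\label{eq-Series}
\Theta(u)=\sum_{i\geq0}f(uy^i)z^{-i-1}.
\end{equation}
There is an $i<s$ with $R_i=R$. For this $i$, the element $f(y^i)$ is a nonzero noncommutative
polynomial of degree $i$, evaluated at $X_0,\ldots,X_g$. Since $\M_s(\C)$ has no polynomial identity of
degree less than $2s$, we conclude that $\Theta(1)\neq0$.
\medskip

\noindent\emph{Step 1: construction of $M$.}
We use the classical realization of a series from its Hankel matrix (cf.~\cite{Fliess}).
For $\alpha,\beta\geq0$, let $\kappa(\alpha,\beta)$ be the codimension in $\Delta\otimes F_\alpha$ of
\begin{equation*}
J_{\alpha,\beta}=\{u\in\Delta\otimes F_\alpha:\ \Theta(vu)=0\text{ for all }v\in F_\beta\}.
\end{equation*}
The function $\kappa$ is positive and is nondecreasing in each variable. If $u\in U$ and $v\in R_{N-1-b}$,
then $\Theta(vu(z-y))=f(vu)=0$. The subspace $(\Delta\otimes U)(z-y)$ has codimension $r$ in
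$\Delta\otimes UR_1$, and $UR_1\supseteq R_{a+1}$. Therefore
\begin{equation*}
\kappa(a+1,N-1-b)\leq r\leq\min\{a+1,N-1-b\}.
\end{equation*}
Starting at $(a+1,N-1-b)$, decrease either index by one whenever doing so decreases $\kappa$.
This preserves $1\leq\kappa(\alpha,\beta)\leq\min\{\alpha,\beta\}$, so we arrive at $\alpha,\beta\geq1$ with
\begin{equation}\label{eq-Flat}
\rho:=\kappa(\alpha,\beta)=\kappa(\alpha-1,\beta)=\kappa(\alpha,\beta-1).
\end{equation}
Here $\rho\leq r\leq d$, and at most $r-\rho$ steps were taken. Put $t=\alpha+\beta$ and
$l=t-\rho+1$. Then $l\geq N+1-(r+b-a)$, so \eqref{eq-Slow} and \eqref{eq-Admissible} give
\begin{equation}\label{eq-Ell}
l\geq N+1-d\geq2d-1,\qquad l\geq b+2 .
\end{equation}

Let $M=(\Delta\otimes F_\alpha)/J_{\alpha,\beta}$. By \eqref{eq-Flat}, each class $[u]$ has a
representative $u\in\Delta\otimes F_{\alpha-1}$, and we set $x_h[u]=[x_hu]$. This is well defined,
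since $x_hJ_{\alpha-1,\beta}\subseteq J_{\alpha,\beta-1}=J_{\alpha,\beta}$. Let $e=[1]$ and
$\phi[u]=\Theta(u)$. Induction on the length of $v$ shows that $\phi(v[u])=\Theta(vu)$ for all words
$v\in F_\beta$ and all $u\in\Delta\otimes F_\alpha$. Since $we=[w]$ for $w\in F_\alpha$, we obtain
\begin{equation}\label{eq-Realize}
\phi(pe)=\Theta(p),\qquad p\in F_t .
\end{equation}

The spans of $F_0e,F_1e,\ldots$ increase strictly until they fill $M$, so $F_{\rho-1}e$ spans $M$.
Dually, the functionals $\phi v$ with $v\in F_{\rho-1}$ separate the points of $M$. The value of such a
functional at $ze-\sum_hX_hx_he$ is $\Theta(v(z-y))=f(\bar v)=0$. This proves (1).
If $p$ is as in (2) and $v,w\in F_{\rho-1}$, then $vpw\in F_t$ by \eqref{eq-Ell}, and so
$\phi(vpwe)=0$. This proves (2).
\medskip

\noindent\emph{Step 2: growth of $\Lambda$.}
The $\Delta$-dual $M^*$ is a right $F$-module. If $p\in F_l$ and $\bar p=0$, then $\phi p$
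vanishes on $F_{\rho-1}e$ by \eqref{eq-Realize}. Thus $\sigma(\bar p)=\phi p$, for $p\in F_l$, defines a
$\C$-linear map $\sigma:R_l\to M^*$, and $\sigma(u\bar x_h)=\sigma(u)x_h$ for $u\in R_{l-1}$.

We claim that $R_{\rho-1}W\subseteq R_{l-1}$. If $\rho-1\leq a+1-r$, then $R_{\rho-1}W\subseteq R_b$.
Otherwise $R_{\rho-1}W\subseteq R_j$ with $j=(r+b-a)+\rho-2\leq2d-2$. In both cases the claim
follows from \eqref{eq-Ell}.

Let $\mathcal V$ be the set of words of length less than $\rho$, and define
\begin{equation*}
\omega:WR_1\to(M^*)^{\mathcal V},\qquad\omega(u)=(\sigma(\bar vu))_{v\in\mathcal V}.
\end{equation*}
Then $\omega(W)F_1=\omega(WR_1)$, so $\dim\omega(W)F_1/\omega(W)\leq r$. We identify $\Lambda$ with
a right $F$-submodule of $(M^*)^{\mathcal V}$ by the injective map
$\lambda\mapsto(\phi v\lambda)_{v\in\mathcal V}$. Since $\rho+r-2\leq l$, we have
$\omega(R_{r-1})=\Lambda_{r-1}$. Hence $W'=\omega(W)\cap\Lambda$ contains $\Lambda_{r-1}$, and
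$W'\Lambda_1/W'$ embeds in $\omega(W)F_1/\omega(W)$. Lemma \ref{LemmaBergman} now gives (3).
\medskip

\noindent\emph{Step 3: a dimension count.}
Make $D\otimes R$ into an $O$-module by setting $z\cdot u=uy$. This action commutes with left
multiplication by $R$. By \eqref{eq-Series}, for $q\in O$ and $u\in D\otimes R$,
\begin{equation}\label{eq-Proper}
\text{the proper part of $q\,\Theta(u)$ is $\Theta(q\cdot u)$}.
\end{equation}
Let $M_j$ be the $O$-submodule of $M$ generated by $F_je$, and let
\begin{equation*}
Y_j=\{u\in D\otimes R:\ \Theta(vu)=0\text{ for all }v\in R_j\}.
\end{equation*}
The $Y_j$ are $O$-submodules with $R_1Y_{j+1}\subseteq Y_j$ and $f(Y_j)=0$. Put $\nu=N+3-2\rho$,
which is positive. We claim that
\begin{equation}\label{eq-Count}
\dim_D M_l/M_{\rho-1}+\dim_DY_{\rho-1}\leq\dim R-\rho\nu .
\end{equation}

Choose $v_1,\ldots,v_\rho\in\mathcal V$ so that the functionals $\phi v_i$ identify $M$ with the
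space $\Delta^\rho$ of row vectors. For $u\in D\otimes R$, let $\Psi(u)=(\Theta(\bar v_iu))_{i=1}^\rho$.
By \eqref{eq-Realize}, $pe=\Psi(\bar p)$ for $p\in F_l$. So by \eqref{eq-Proper}, the $D$-space $E$ of
proper vectors in $M_l$ lies in the range of $\Psi$. Since $\Psi$ vanishes on $Y_{\rho-1}$,
\begin{equation*}
\dim_DE\leq\dim R-\dim_DY_{\rho-1}.
\end{equation*}
Let $H\in\M_\rho(\Delta)$ be an invertible matrix whose rows have the form $we$ with $w\in\mathcal V$.
Then $O^\rho H\subseteq M_{\rho-1}$. Because $f(R_{N-1})=0$, the entries of $H$ involve only
powers $z^{-i}$ with $i\geq\nu$. Any vector in $M_l$ can be written as $qH$ with $q\in\Delta^\rho$,
and replacing $q$ by its proper part gives a vector of $E$. Thus $E\to M_l/M_{\rho-1}$ is onto.
Its kernel contains all $qH$ with $q\in O^\rho$ of degree less than $\nu$, and these form a space of
dimension $\rho\nu$. This proves \eqref{eq-Count}.
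\medskip

\noindent\emph{Step 4: passage to the block $S$.}
For $\rho-1\leq j\leq l-1$, put $i=t-1-j$; this index runs through the same range. The
numbers
\begin{equation*}
\dim_DM_{j+1}/M_j+\dim_DY_i/Y_{i+1}
\end{equation*}
have sum at most $\dim R-\rho\nu$, and there are $l-\rho+1\geq N+2-d-\rho$ of them. By
\eqref{eq-Room}, one of them is less than $m$. Fix the corresponding $j$ and $i$.
Lemma \ref{LemmaIrreducible} provides $\psi\in Z[z]$, prime to $\chi$, such that
\begin{equation*}
\psi M_{j+1}\subseteq M_j,\qquad\psi\cdot Y_i\subseteq Y_{i+1}.
\end{equation*}

Let $1_S$ be the identity of $S$. We show that $1_SY_i=0$. Since $\chi$ annihilates $D\otimes S$,
it suffices to treat the $\chi$-primary component $Y$ of the torsion $Z[z]$-module $Y_i$.
We have $Y=\psi\cdot Y\subseteq Y_{i+1}$, so $R_1Y\subseteq Y$. Hence $1_SY$ is a left ideal of
$\M_m(D)$ which is contained in $Y$. It consists of the matrices whose rows lie in some
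$O$-submodule $Q\subseteq D^m$. As $f(Y)=0$ and $f(S)\neq0$, we have $\dim_DQ<m$. Since $\chi$
annihilates $Q$, Lemma \ref{LemmaIrreducible} forces $Q=0$.

Suppose that $\sum_wq_w\,we=0$, where $q_w\in O$ and the words $w$ have length at most $j+1$.
Apply $\phi v$ with $v\in F_i$ and take proper parts. By \eqref{eq-Realize} and \eqref{eq-Proper},
$\sum_wq_w\cdot\bar w\in Y_i$. Therefore $\pi(we)=1_S\bar w$ defines an $O$-linear map
$\pi:M_{j+1}\to D\otimes S$. Since $\psi$ acts invertibly on $D\otimes S$, this map extends to
\begin{equation*}
\bigcup_{c\geq0}\psi^{-c}M_{j+1}=\bigcup_{c\geq0}\psi^{-c}M_j .
\end{equation*}
This union is invariant under $F$. The identity $\pi(x_h\xi)=\bar x_h\pi(\xi)$ holds on it, because it
holds on $M_j$. So if $p\in F$ vanishes in $\Lambda$, then $1_S\bar p=\pi(pe)=0$. Thus $F\to S$ factors
through $\Lambda$, and Lemma \ref{LemmaTsen} gives $m\leq\rho$. This proves (4).
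\end{proof}

\section{The bound $3n-3$}\label{SectionBound}

Theorem \ref{TheoremGrowth} yields lower bounds for the numbers $d_k(R)$, which we add up using
\begin{equation}\label{eq-Sum}
\sum_{k=0}^N\min\{k+1,\ N-k+1,\ m\}=m(N+2-m),\qquad 2m\leq N+2 .
\end{equation}
This settles Theorem \ref{TheoremMain} apart from one case of equality, which the
Cayley--Hamilton theorem excludes.

\begin{proof}[Proof of Theorem \ref{TheoremMain}]
The two tuples make $\C^n$ into an $F$-module in two ways. Suppose that their traces agree up to
length $3n-3$, but not on all words. Let $R$ be the image of $F$ on the direct sum of those simple modules
whose multiplicities as composition factors of the two modules differ. The difference of the
traces is a functional $f$ on $R$ which is nonzero on every block and vanishes on $R_{N-1}$, where
$N=3n-2$. Let $m\leq n$ be the largest size of a block. The sizes sum to at most $2n$, so
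$\dim R\leq2nm$.

If $1\leq\rho\leq d\leq m$, then the right side of \eqref{eq-Room} equals
\begin{equation}\label{eq-Enough}
m(3n-d)+\rho(3n+1-2\rho-m)>2nm\geq\dim R .
\end{equation}
So if $d=d_k(R)\leq\min\{k,N-k,m-1\}$ for some $k$, Theorem \ref{TheoremGrowth} gives the
contradiction $m\leq\rho\leq d<m$. Therefore $d_k(R)\geq\min\{k+1,N-k+1,m\}$ for $0\leq k\leq N$, and
\begin{equation*}
m(3n-m)\leq\dim R\leq2nm
\end{equation*}
by \eqref{eq-Sum}. It follows that $m=n$ and that equality holds throughout. In particular,
\begin{equation*}
R=\M_n(\C)\oplus\M_n(\C),\qquad d_n(R)=n .
\end{equation*}

Since $n\geq2$, we may apply Theorem \ref{TheoremGrowth} with $k=d=n$. By \eqref{eq-Enough}, both
blocks are quotients of $\Lambda$ and $\rho=n$. By (2), every relation of degree at most $n$ in
$R$ holds in $\Lambda$, so $d_n(\Lambda)\leq n$. Moreover, the values of any $u\in F_1$ on our two tuples
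have the same characteristic polynomial, because $n\leq3n-3$. Using (2) again, we see that
\begin{equation}\label{eq-Algebraic}
\text{every element of $\Lambda_1$ is algebraic over $\C$}.
\end{equation}

We next show that $d_j(\Lambda)\leq n$ for $j\geq n$. Let $V=D\otimes\Lambda_{n-1}$. By (1), evaluation
at $e$ maps $\Delta\otimes_D(V+Vy)$ onto $M$ and annihilates $(\Delta\otimes_DV)(z-y)$. Right
multiplication by $z-y$ is injective, as one sees by clearing denominators and looking at the leading
coefficient in $z$. Hence $\dim_D(V+Vy)\geq\dim_DV+n$, which forces $V+Vy=D\otimes\Lambda_n$.
Multiplying on the left by $\Lambda_{j-n}$, we find that right multiplication by $y$ maps
$D\otimes(\Lambda_{j-1}/\Lambda_{j-2})$ onto $D\otimes(\Lambda_j/\Lambda_{j-1})$ for all $j\geq n$.
This proves the assertion, and so $\dim\Lambda_j\leq nj+O(1)$.

By Lemma \ref{LemmaTsen}, $\Lambda$ is prime with central localization $\M_n(\Bbbk)$. Its center
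is larger than $\C$, since $\Lambda$ has two distinct maximal ideals. Choose nonzero central multiples
$\lambda_1,\ldots,\lambda_n\in\Lambda$ of the diagonal matrix units. The left ideals
$\Lambda\lambda_i$ are independent. They are also infinite-dimensional, since the center contains a
transcendental element. Thus each $\dim\Lambda_j\lambda_i$ is strictly increasing in $j$, while
\begin{equation*}
\sum_{i=1}^n\dim\Lambda_j\lambda_i\leq nj+O(1).
\end{equation*}
Consequently $E_j=\Lambda_j\lambda_1/\Lambda_{j-1}\lambda_1$ is one-dimensional for all large $j$.
For each such $j$, the elements of $\Lambda_1$ which induce the zero map $E_j\to E_{j+1}$ form a
hyperplane. Choose $u\in\Lambda_1$ outside these countably many hyperplanes. For large $j$, each
power $u^c$ maps $E_j$ onto $E_{j+c}$, so the powers of $u$ are linearly independent. This contradicts
\eqref{eq-Algebraic} and proves the first assertion of the theorem. The second follows from Specht's
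theorem, and the third from Example \ref{ExampleSharp}.
\end{proof}

\section{An application: lengths of matrix algebras}\label{SectionLength}

The \emph{length} of a set of $n\times n$ matrices is the least $\ell$ such that the words of length at
most $\ell$ span the unital algebra generated by the set. Paz \cite{Paz} conjectured that
$\ell\leq2n-2$. The general bounds of Shitov \cite{Shitov} and Sprung \cite{Sprung} are asymptotic to
$2n\log_2n$. We do not prove the conjecture in full, but we obtain a linear bound with constant
$3/\sqrt2\approx2.12$.

\begin{Theorem}\label{TheoremLength}
Every subset of $\M_n(\C)$ has length less than $3n/\sqrt2-2$. If $n\leq10$, its length is at most $2n-2$.
\end{Theorem}

\begin{proof}
We may assume that the set is finite. A block triangular set whose two diagonal parts have lengths
$\ell_1$ and $\ell_2$ has length at most $\ell_1+\ell_2+1$ \cite[Cor.~3]{Markova}. By induction and
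Burnside's theorem, we may therefore assume that the set generates $R=\M_n(\C)$.

Suppose that $2n-1\leq N\leq\ell$, and choose $f\neq0$ vanishing on $R_{N-1}$. Put $L=N+2>2n$ and
$m=\min\{n,\lfloor L/3\rfloor+1\}$. For $\rho\leq d\leq L/3$ we have
\begin{equation*}
n(L-d-\rho)+\rho(L+1-2\rho)\geq n(2L/3-\rho)+\rho L/3>n^2 .
\end{equation*}
Indeed, the middle expression is affine in $\rho$ and exceeds $n^2$ at $\rho=0$ and at $\rho=L/3$.
So \eqref{eq-Room} holds for the block $R$, and Theorem \ref{TheoremGrowth} rules out
$d_k(R)\leq\min\{k,N-k,m-1\}$. By \eqref{eq-Sum},
\begin{equation}\label{eq-Paz}
m(L-m)\leq n^2 .
\end{equation}
This excludes $m=n$. Thus $L/3<m<L/2$, and \eqref{eq-Paz} gives $2L^2/9<n^2$. Taking $N=\ell$
proves the first assertion, which implies the second for $n\leq8$. For $n=9$ and $n=10$, take
$N=2n-1$. Then \eqref{eq-Paz} reads $7\cdot12\leq81$ and $8\cdot13\leq100$, and both are false.
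\end{proof}

\section{Dimensions eight and above}\label{Section78}

For $n\geq8$, no comparison of words with their reverses can decide whether $T$ is UECSM.
The obstruction found in \cite{UET} consists of irreducible summands which are carried to their transposes by
skew-symmetric unitary matrices. An analogue of the Frobenius--Schur indicator detects these summands
and their multiplicities.

Let $\mathcal A$ be the unital algebra generated by $T$ and $T^*$, with inner product $\tr Y^*X$.
Choose polynomials $p_j$ such that the matrices $p_j(T,T^*)$ form an orthonormal basis of $\mathcal A$.
By Theorem \ref{TheoremLength}, it is enough to apply the Gram--Schmidt process to the words of length
less than $3n/\sqrt2-2$. Extend reversal linearly to polynomials, and put
\begin{equation*}
\Omega(T)=\sum_j\widetilde p_j(T,T^*)\,p_j(T,T^*)^* .
\end{equation*}

\begin{Theorem}\label{TheoremAll}
Let $n\geq2$. A matrix $T\in\M_n(\C)$ is UECSM if and only if it satisfies \eqref{eq-Reverse} and
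$\det(I+\mu\,\Omega(T))\neq0$ for every odd integer $\mu$ with $1\leq\mu\leq n$.
\end{Theorem}

\begin{proof}
By Corollary \ref{CorollaryUET}, we may assume that $T=QT^tQ^*$ for some unitary $Q$. The linear map
$X\mapsto QX^tQ^*$ sends $p(T,T^*)$ to $\widetilde p(T,T^*)$, so $\Omega(T)$ is independent of the
choice of the $p_j$. We may also assume that $T=\bigoplus_iT_i\otimes I_{\mu_i}$, where the $T_i$ are
pairwise inequivalent and have no nontrivial reducing subspaces. Transposition permutes the classes of the
$T_i$ and preserves their multiplicities. If $T_i=Q_iT_i^tQ_i^*$ with $Q_i$ unitary, then Schur's lemma
gives $Q_i^t=\varepsilon_iQ_i$, where $\varepsilon_i=\pm1$.

Compute $\Omega(T)$ using the normalized matrix units $\mu_i^{-1/2}E_{ab}\otimes I_{\mu_i}$ of each block
of $\mathcal A$. A block with $T_i\not\cong T_i^t$ is sent to a different block by reversal, so it
contributes zero. A block with $T_i\cong T_i^t$ contributes
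\begin{equation*}
\frac1{\mu_i}\sum_{a,b}Q_iE_{ba}Q_i^*E_{ba}\otimes I_{\mu_i}
=\frac1{\mu_i}Q_i\overline{Q_i}\otimes I_{\mu_i}=\frac{\varepsilon_i}{\mu_i}I .
\end{equation*}
The determinant condition therefore says that $\mu_i$ is even whenever $\varepsilon_i=-1$.

The symmetric unitary matrices are those of the form $UU^t$ with $U$ unitary. Hence $T$ is UECSM
if and only if $Q$ can be chosen symmetric. When $T_i\cong T_i^t$, Schur's lemma shows that $Q$ has
a direct summand $Q_i\otimes W_i$, with $W_i$ unitary of size $\mu_i$. If $Q$ is symmetric and
$\varepsilon_i=-1$, then $W_i$ is skew-symmetric, so $\mu_i$ is even. Conversely, if the parity condition
holds, we can choose unitary matrices $W_i$ with $W_i^t=\varepsilon_iW_i$, and then each $Q_i\otimes W_i$ is symmetric.
The remaining summands pair off, up to unitary equivalence, as $T_i\oplus T_i^t$. For these the symmetric
unitary matrix $\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$ serves.
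\end{proof}

The last example shows that in large dimensions some condition which is nonlinear in the traces is unavoidable.

\begin{Example}
By \cite{UET}, there is a matrix $T_0\in\M_8(\C)$ with $T_0\cong T_0^t$ which is not UECSM. Let $n\geq16$.
By the parity condition in the preceding proof, $T=T_0\oplus0_{n-8}$ is not UECSM, whereas
$T'=T_0\oplus T_0\oplus0_{n-16}$ and $0_n$ are. For every polynomial $p$,
\begin{equation*}
2\tr p(T,T^*)=\tr p(T',T'^*)+\tr p(0_n,0_n).
\end{equation*}
Thus no family of equations of the form $\tr p(T,T^*)=0$ characterizes the UECSM matrices in $\M_n(\C)$.
\end{Example}

\end{document}
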